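# Universal Coarsening of Kibble-Zurek Domain Walls without a Scaling Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of weakly and strongly coupled systems in two dimensions show that the length of domain walls crosses over from Kibble-Zurek scaling to a $t^{-1/2}$ decay. This has been explained by assuming dynamic scaling. We prove it for thin walls that start from the Kibble-Zurek mosaic and move by curvature. The mean wall length obeys matching upper and lower bounds at all times and quench rates. At late times it has a universal amplitude, and its full distribution converges to a law fixed by critical percolation. For walls seeded by a Gaussian field, we prove the growth law up to a logarithmic factor. The coupling enters the late-time laws only through the wall mobility, which we derive for a holographic scalar.

---

Few statements about a system driven through a phase transition are independent of its microscopic details. The Kibble-Zurek mechanism (KZM) provides one [1]. Let the correlation length and relaxation time diverge as $\xi=\xi_0|\varepsilon|^{-\nu}$ and $\tau=\tau_0|\varepsilon|^{-z\nu}$, and let $\varepsilon=t/\tau_Q$. The KZM predicts that independent domains of size $\hat\xi$ appear at a time $\hat t$, with

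$$\hat t=\tau_0\left(\frac{\tau_Q}{\tau_0}\right)^{\frac{z\nu}{1+z\nu}},\qquad \hat\xi=\xi_0\left(\frac{\tau_Q}{\tau_0}\right)^{\frac{\nu}{1+z\nu}}.\tag{1}$$

For point defects, this universality extends to the number statistics [2]. Extended defects have been studied in Ising materials [3], holographic superfluids [4] and Rydberg arrays [5]. They continue to shrink under their own tension after they form. The dynamic scaling hypothesis [6] assumes that a single length $R(t)$ governs this coarsening. For a slow quench, Biroli et al. [7] proposed

$$R(t)\sim\xi[\varepsilon(t)]^{1-z/z_d}\,t^{1/z_d},\tag{2}$$

where $z_d$ is the coarsening exponent.

Ma, Shi, Zhang and del Campo [8] simulated domain walls in a holographic model and in a Ginzburg-Landau model. They found a wall length close to $\tau_Q^{-1/4}$ at early times, followed by a $t^{-1/2}$ decay, which gives $\tau_Q^{-1/2}$ at a fixed large condensate. They explained this by Eq. (2) with $z_d=2$. For the slowest quenches they found a bimodal length distribution, which they regarded as nonuniversal.

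Exact results on this regime are partial. Arenzon et al. derived the distribution of the areas enclosed by walls from critical percolation [9], whose geometry also appears in slow cooling [10]. An area gives no upper bound on a perimeter, however, and their treatment of lengths is approximate. The method of Kohn and Otto [11] shows that coarsening cannot be too fast on time average, but not that it takes place. Hairer, Lê and Rosati [12] proved that Allen-Cahn dynamics turns weak random data into walls that move by curvature. To our knowledge, neither the $t^{-1/2}$ law for the wall length nor the scaling of its distribution has been proved for curvature flow from a disordered state.

Here we prove both. We first fix the model, which consists of an equation of motion for thin walls and the KZM initial state. We then bound the mean length throughout the crossover and construct the late-time limit.

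*Gravitational background and wall motion.* Consider a real probe scalar $\Psi$ with a $Z_2$-symmetric potential on the AdS$_4$ black brane with metric

$$g=\zeta^{-2}\left[-f\,dt^2-2\,dt\,d\zeta+dx^2+dy^2\right],\qquad f=1-(\zeta/\zeta_h)^3.\tag{3}$$

Let $\Psi_0(\zeta,n)$ be a static wall in the ordered phase, where $n$ is the coordinate across it. To leading order in gradients, a wall of curvature $\kappa$ moves with normal velocity

$$v=\mathcal D\kappa,\qquad \mathcal D=\frac{\int dn\int_0^{\zeta_h}d\zeta\,\zeta^{-2}(\partial_n\Psi_0)^2}{\zeta_h^{-2}\int dn\,(\partial_n\Psi_0)^2|_{\zeta_h}},\tag{4}$$

as shown in Appendix A. This is the Allen-Cahn law [13], with the horizon supplying the friction. A Ginzburg-Landau field with damping $\eta$ obeys the same law with $\mathcal D=1/\eta$.

We take $v=\mathcal D(t)\kappa$, with any $\mathcal D(t)>0$, as the definition of the dynamics. A wall $\gamma$ with arclength $l$ then follows the curve shortening flow

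$$\partial_s\gamma=\partial_l^2\gamma,\qquad s=\int_{\hat t}^{t}\mathcal D(t')\,dt'.\tag{5}$$

We write $\gamma_s$ for the wall at time $s$. A smooth simple loop stays smooth and simple until it shrinks to a round point, and disjoint loops stay disjoint [14]. Its enclosed area $A$ and length $L$ satisfy

$$\frac{dA}{ds}=-2\pi,\qquad \frac{dL}{ds}=-K,\qquad K=\oint\kappa^2\,dl.\tag{6}$$

We set $L=K=0$ once the loop has disappeared.

*Initial conditions.* We represent the KZM state by the usual mosaic [1,15]. The plane is tiled by hexagons of side $\hat\xi$, and each takes the sign $+$ or $-$ independently with probability $1/2$. The walls separate opposite signs. We round their corners in a fixed smooth way within a distance $\hat\xi/10$, and shift the tiling at random to make the ensemble translation invariant. This is critical site percolation on the triangular lattice, so all walls are disjoint finite loops.

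For a translation-invariant quantity $F(\gamma)$, let $\langle F\rangle$ be the expected sum of $F$ over the initial loops centered in a unit square. The mean wall length per unit area is then $\rho(s)=\langle L(\gamma_s)\rangle$. Below, $c$ and $C$ are positive constants, independent of $s$ and $\hat\xi$, whose values may change from line to line.

*Scaling of the average wall length.* Our first result is that, for every $\hat\xi>0$ and every $s\ge0$,

$$\boxed{\ \frac{c}{\sqrt{\hat\xi^2+s}}\le\rho(s)\le\frac{C}{\sqrt{\hat\xi^2+s}}\ }\tag{7}$$

The difficult half is the upper bound. It fails for special states such as parallel stripes, so its proof must use the initial randomness, although the statistics at time $s$ are unknown. We carry the initial information forward with a family of monotone quantities.

Let $x_\theta(u)$ be the coordinate of the point $\gamma(u)$ in the direction $\theta$. Define the length at resolution $r>0$ by

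$$L_r=\frac12\int_0^\pi V_r(\theta)\,d\theta,\qquad V_r(\theta)=\sup\sum_i\big(|x_\theta(u_{i+1})-x_\theta(u_i)|-r\big).\tag{8}$$

The supremum runs over finite cyclically ordered sets of points, including the empty set. The quantity $V_r$ is known as the truncated variation [16]. It is an integrated form of the strip-crossing numbers with which Lauer bounded the length of a single evolving curve [17]. We need three facts about it.

First, $L_r$ never increases:

$$L_r(\gamma_s)\le L_r(\gamma_0).\tag{9}$$

Only sets of at most $L/r$ points matter in Eq. (8), so the supremum is attained and is locally Lipschitz in $s$. In a maximizing set the increments are nonzero and alternate in sign, since otherwise deleting a point would gain $r$. Thus $V_r=\sum_i[2\sigma_ix_\theta(u_i)-r]$ with alternating signs $\sigma_i$. This expression is at most $V_r$ for any other positions of the points, so each $u_i$ is a local maximum of $\sigma_ix_\theta$. Equation (5) gives $\sigma_i\partial_sx_\theta(u_i)\le0$. Using the same points at time $s-h$ yields $V_r(s-h)\ge V_r(s)-O(h^2)$, which proves Eq. (9).

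Second, the length missed at resolution $r$ costs curvature. For almost every $\theta$, the function $x_\theta$ has a finite number $n_\theta$ of critical points. Choosing them in Eq. (8) gives $V_r\ge\oint|\partial_lx_\theta|\,dl-rn_\theta$. We integrate over $\theta$ and use $\int_0^\pi n_\theta\,d\theta=\oint|\kappa|\,dl\le\sqrt{LK}$ to obtain

$$L\le L_r+\frac r2\sqrt{LK}.\tag{10}$$

Third, $L_r$ is small in the initial state. Let $N_r(\gamma)$ be the largest number of nonoverlapping arcs of $\gamma$ whose endpoints are at least $r$ apart. An increment $\Delta$ in Eq. (8) contains at least $|\Delta|/r-1$ such arcs, so $V_r\le rN_r$. Appendix B shows that $\langle N_r(\gamma_0)\rangle\le C/r^2$. Hence there is a constant $\beta$ such that

$$\langle L_r(\gamma_0)\rangle\le\frac{\pi r}{2}\langle N_r(\gamma_0)\rangle\le\frac{\beta}{r}\qquad\text{for all }r>0.\tag{11}$$

We now average Eq. (10) at time $s$. Equation (6) gives $\langle K\rangle=-\rho'$ for almost every $s$. With Eqs. (9) and (11) and the Cauchy-Schwarz inequality,

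$$\rho\le\frac\beta r+\frac r2\sqrt{-\rho\rho'}.$$

The choice $r=2\beta/\rho$ turns this into

$$\frac{d}{ds}\,\rho^{-2}\ge\frac1{2\beta^2}.\tag{12}$$

Coarsening therefore never stalls. Since $\rho(0)\le C/\hat\xi$, the upper bound in Eq. (7) follows.

The lower bound uses the area law, following the idea of Ref. [9]. Put $R^2=\hat\xi^2+4s$. By Eq. (B1), there is a constant $m$ such that, with probability at least $1/2$, a $+$ circuit surrounds the origin between radii $R$ and $mR$, and a $-$ circuit does so between $mR$ and $m^2R$. A wall separates the two circuits and encloses an area between $\pi R^2$ and $\pi m^4R^2$. Walls with areas in this range thus have number density at least $1/(2\pi m^4R^2)$. At time $s$ each still encloses an area of at least $\pi R^2/2$, so its length is at least $\sqrt2\pi R$. Hence $\rho\ge1/(\sqrt2\,m^4R)$, which completes the proof of Eq. (7).

*Domain coarsening and wall statistics.* Our second result sharpens Eq. (7) to an asymptotic equality. There is a pure number $\Lambda\in(0,\infty)$ such that

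$$\boxed{\ \sqrt s\,\rho(s)\longrightarrow\Lambda\quad\text{as }s/\hat\xi^2\to\infty\ }\tag{13}$$

Two known constants of critical percolation [18,19] confine it to

$$\frac1{4\sqrt6}\le\Lambda\le\frac{\pi\sqrt6}{4}.\tag{14}$$

The approximate theory of Ohta, Jasnow and Kawasaki [20] gives $1/4$, within this range.

For mean-field exponents, $\hat\xi^2\propto\hat t\propto\tau_Q^{1/2}$ and $\mathcal D$ is finite at the transition. Equation (7) then gives $\rho\sim\tau_Q^{-1/4}$ for $t\sim\hat t$, and $\rho\sim t^{-1/2}$ for $t\gg\hat t$. At a fixed depth $\varepsilon$ in the ordered phase, which fixes the adiabatic condensate, Eq. (13) gives

$$\rho\simeq\Lambda\left[\tau_Q\int_0^\varepsilon\mathcal D(\varepsilon')\,d\varepsilon'\right]^{-1/2}\qquad(\tau_Q\to\infty).\tag{15}$$

These are the three wall-length laws of Ref. [8], where the last exponent was fitted as $-0.488$ at strong coupling and $-0.499$ at weak coupling. Equation (15) adds that the amplitude is the same at any coupling once the mobility is factored out. For general exponents with $\mathcal D\propto\xi^2/\tau$ and $1+\nu(z-2)>0$, we have $s\propto t\,\xi^{2-z}$ for $t\gg\hat t$, which yields Eq. (2) with $z_d=2$.

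Our third result concerns fluctuations. Let $L^{(w)}$ be the wall length at time $s$ inside a disc of radius $w\sqrt s$. For every $w>0$,

$$\boxed{\ L^{(w)}/\sqrt s\ \text{ converges in distribution to a law }P_w\quad\text{as }s/\hat\xi^2\to\infty\ }\tag{16}$$

The law $P_w$ depends only on $w$. It has mean $\pi w^2\Lambda$ and gives positive probability to zero length. A peak at zero length, of the kind seen in a periodic box in Ref. [8], therefore does not by itself signal a loss of universality.

The limit has a concrete description. In units of $\sqrt s$ the cell size tends to zero, and the initial walls converge to the conformal loop ensemble CLE$_6$ [21]. The limiting pattern is this ensemble evolved for unit time. Its loops have infinite length and touch themselves, so we must show that their evolution is well defined. Lauer raised this question for limits of simple curves [17].

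Two estimates settle it for these loops. Equations (9) and (10) imply $L-r^2K/4\le2L_r(\gamma_0)$. With $r=2\sqrt s$ the left side equals $d(sL)/ds$, and integration gives

$$L(\gamma_s)\le\frac{\pi}{2s}\int_0^{2\sqrt s}r^2N_r(\gamma_0)\,dr.\tag{17}$$

This bound does not involve the initial length.

For the second estimate, take two smooth simple loops with $|\gamma_0(u)-\gamma_0'(u)|\le\delta\le1$. Suppose both satisfy $N_r\le Hr^{-p}$ for $r\le1$, with $H\ge1$ and $1\le p<2$. As long as both exist, the regions they enclose differ by an area

$$|\Omega_s\triangle\Omega_s'|\le C_pH\delta^{2-p}.\tag{18}$$

We prove Eq. (18) in Appendix C, and Eqs. (13), (14) and (16) in Appendix D.

*Discussion and Conclusions.* For thin walls formed by the KZM, we have proved the crossover to $t^{-1/2}$ coarsening, the existence of a universal amplitude, and the scaling of the full length distribution.

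The exponent is not special to the mosaic. Linear amplification of weak noise produces a smooth Gaussian field [12,22]. If the initial walls are the zero lines of a centered Gaussian field with covariance $e^{-|x|^2/2\hat\xi^2}$, Appendix E gives

$$\frac{c}{\sqrt{\hat\xi^2+s}}\le\rho(s)\le\frac{C\ln^2(2+s/\hat\xi^2)}{\sqrt{\hat\xi^2+s}}.\tag{19}$$

Thus $z_d=2$ in this case too. We expect Eqs. (13) and (16) to hold for this field, but have not proved them.

The proofs concern the noiseless flow (5) in the infinite plane. The reduction of a field theory to this flow is a gradient expansion, which we carry out for a real bulk scalar. For the Abelian-Higgs model of Ref. [8], which also has a conserved charge, motion by curvature remains an assumption. The exact value of $\Lambda$ and the distribution in a periodic box are open.

## Appendix A: Wall motion from the bulk equation

Let $\Box\Psi=\partial_\Psi U$, where $U(\Psi,\zeta;\varepsilon)$ is even in $\Psi$. We take $m^2=-2$ at the boundary and no source, so that $\Psi=O(\zeta^2)$, and require regularity at the horizon. In the metric (3),

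$$\partial_\zeta(\zeta^{-2}f\partial_\zeta\Psi)+\zeta^{-2}\nabla^2\Psi-\zeta^{-4}\partial_\Psi U=2\zeta^{-1}\partial_\zeta(\zeta^{-1}\partial_t\Psi).\tag{A1}$$

Let $n$ be the outward distance from a wall that moves inward with speed $v$. To first order, $\nabla^2=\partial_n^2+\kappa\partial_n$ and $\partial_tn=v$. Writing $\Psi=\Psi_0+\Psi_1$ and $\chi=\partial_n\Psi_0$, we find

$$\mathcal L\Psi_1+\kappa\zeta^{-2}\chi=2\zeta^{-1}\partial_\zeta\left[\zeta^{-1}(v\chi+\dot\varepsilon\,\partial_\varepsilon\Psi_0)\right],\tag{A2}$$

where $\mathcal L=\partial_\zeta\zeta^{-2}f\partial_\zeta+\zeta^{-2}\partial_n^2-\zeta^{-4}\partial_\Psi^2U$.

Translation invariance gives $\mathcal L\chi=0$. The operator is symmetric because $f(\zeta_h)=0$ and the fields decay at the boundary. We multiply Eq. (A2) by $\chi$ and integrate over $n$ and $\zeta$. The term with $\dot\varepsilon$ is odd in $n$ and drops out. The term with $v$ is the total derivative $v\,\partial_\zeta(\chi^2/\zeta^2)$ and reduces to its horizon value. The result is Eq. (4). Horizon formulas for kinetic coefficients also arise in nearly critical holographic superfluids [23].

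## Appendix B: Crossing estimates for the mosaic

We use standard facts about critical percolation [24]. By the Russo-Seymour-Welsh (RSW) theorem, an annulus or rectangle of fixed shape, large compared with $\hat\xi$, is crossed by a $+$ path with probability between $c$ and $1-c$. Consequently, for some $\alpha\in(0,1]$,

$$\Pr(\text{a path of given sign joins radii }r\text{ and }M)\le C(r/M)^\alpha,\qquad r\ge\hat\xi.\tag{B1}$$

If there is no such path, a circuit of the other sign surrounds the inner disc. By the van den Berg-Kesten inequality, $k$ disjoint $+$ crossings have probability at most $(1-c)^k$.

The counting below is of the type used by Aizenman and Burchard [25]. Let $X(x,r)$ be the number of wall crossings of the annulus with center $x$ and radii $r/4$ and $3r/4$. For $r\le100\hat\xi$, $X$ is bounded by a constant. For larger $r$, the crossings cut the annulus into sectors. At least $X/2$ sectors contain a $+$ crossing of a slightly thinner annulus, so $X$ has a geometric tail. In both cases,

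$$\mathbb E\,X(x,r)^2\le C.\tag{B2}$$

An arc counted by $N_r$ crosses the annulus whenever $x$ is within $r/4$ of its starting point. If $X_\gamma$ is the contribution of one loop to $X$, then

$$N_r(\gamma)\le\frac{16}{\pi r^2}\int X_\gamma(x,r)\,d^2x.\tag{B3}$$

Translation invariance gives $\langle N_r\rangle\le16\,\mathbb EX/(\pi r^2)\le C/r^2$.

We also need the refinement

$$\langle N_r\,\mathbf 1_{\mathrm{diam}\,\gamma\ge M}\rangle\le Cr^{-2}(r/M)^\alpha.\tag{B4}$$

A loop of diameter at least $M$ that contributes to $X(x,r)$ reaches a distance $M/2$ from $x$. For $r>100\hat\xi$ we may assume $M>6r$. The loop then forces a $+$ path from radius $2r$ to radius $M/3$. This event is independent of $X$, so Eq. (B1) gives Eq. (B4).

For $r\le100\hat\xi$, the random shift places a possible wall within $r$ of $x$ with probability at most $Cr/\hat\xi$. Given the shift, the long path has probability at most $C(\hat\xi/M)^\alpha$. The product is at most $C(r/M)^\alpha$ because $\alpha\le1$.

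## Appendix C: Stability of the flow for rough loops

To prove Eq. (18), we join the two loops by a homotopy that sweeps a small area, counted with multiplicity, and show that this area cannot grow.

*The initial homotopy.* Put $r_k=2^{-k}\delta$. Starting at $u=0$, mark a point whenever the loop first reaches distance $r_k$ from the previous mark. This adds at most $N_{r_k}$ marks and leaves arcs of diameter at most $2r_k$.

For $k=0$, use the marks of both loops on each of them. The two inscribed polygons have at most $3H\delta^{-p}$ sides, each of length at most $2\delta$. They are within $\delta$ of each other, so linear interpolation between them sweeps an area of at most $6H\delta^{2-p}$.

Next, refine each polygon by inserting the marks of its own loop for $k=1,2,\dots$, one at a time. An insertion at level $k$ sweeps a triangle of diameter at most $4r_k$. The total area is at most

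$$\sum_{k\ge1}8r_k^2\,Hr_k^{-p}\le C_pH\delta^{2-p}.$$

Interpolating from the level-$k$ polygon to the loop costs at most $2r_kL$, which tends to zero. We stop at a large $k$ and smooth the resulting Lipschitz homotopy. This gives a smooth homotopy $h(u,\lambda)$ from $\gamma_0$ to $\gamma_0'$ with area at most $C_pH\delta^{2-p}$.

*Evolution of the homotopy.* The intermediate curves may cross themselves and become singular under the flow. We avoid this with the lifting of Altschuler and Grayson [26]. Perelman used area comparison for such lifts [27], and Ref. [28] uses the decrease of swept area for planar flows.

Set $\Gamma=(h(u,\lambda),\mu u)\in\mathbb R^2\times(\mathbb R/\mu\mathbb Z)$, with $u\in\mathbb R/\mathbb Z$ and $\mu>0$. For each $\lambda$, the tangent of this curve has a positive vertical component. Such a curve keeps this property and stays smooth for all time under $\partial_s\Gamma=\partial_l^2\Gamma$ [26].

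Write $T=\partial_l\Gamma$, $\mathbf k=\partial_lT$, $Y=\partial_\lambda\Gamma$ and $q=T\cdot\partial_lY$. The commutators $[\partial_s,\partial_l]=|\mathbf k|^2\partial_l$ and $[\partial_\lambda,\partial_l]=-q\,\partial_l$ give

$$\partial_sT=\partial_l^2T+|\mathbf k|^2T,\qquad\partial_\lambda T=\partial_lY-qT,\qquad\partial_sY=\partial_l^2Y-(\partial_lq)T-2q\mathbf k.$$

The swept area is $\int d\lambda\oint|\omega|\,dl$ with $\omega=T\times Y$, and

$$(\partial_s-\partial_l^2)\,\omega=|\mathbf k|^2\omega-2\,\mathbf k\times\partial_\lambda T.\tag{C1}$$

Both $\mathbf k$ and $\partial_\lambda T$ are normal to $T$. Their cross product is therefore parallel to $T$ and orthogonal to $\omega$. For $G=(|\omega|^2+G_0^2)^{1/2}$, with a constant $G_0>0$, it follows that $\partial_sG\le\partial_l^2G+|\mathbf k|^2G$. Since $\partial_s\,dl=-|\mathbf k|^2dl$, the integral $\oint G\,dl$ is nonincreasing. Letting $G_0\to0$ shows the same for the swept area.

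Projection to the plane does not increase area. Parametrized by height, the two end curves obey $\partial_sh=\partial_u^2h/(\mu^2+|\partial_uh|^2)$. At $\mu=0$ this is the planar flow in a uniformly parabolic parametrization. By continuous dependence, the end curves converge to $\gamma_s$ and $\gamma_s'$ as $\mu\to0$, at any time before either disappears. The initial lifted area tends to the area of $h$. Finally, a homotopy must cover every point around which its end curves have different winding numbers. This proves Eq. (18).

*Convergence of lengths.* Let smooth simple loops $\gamma^j$ converge uniformly to a continuous loop $\gamma$, with a common bound $N_r\le Hr^{-p}$ for $r\le1$. We claim that the arclength measures of the evolved loops $\gamma^j_1$ converge to a limit that depends only on $\gamma$.

By Eq. (18), the initial areas converge to some value $2\pi s_*$, and the regions $\Omega^j_s$ converge in measure for every $s<s_*$. If $s_*=0$, the loops have disappeared by $s=1$ for large $j$. Otherwise, fix $s_0>0$ with $3s_0<\min(1,s_*)$.

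Equation (17) bounds $L(\gamma^j_{s_0})$ uniformly in $j$. By Eq. (6), $K$ is then uniformly bounded at some times $s_j\in[s_0,2s_0]$. The relations

$$\frac{dK}{ds}=\oint\left[\kappa^4-2(\partial_l\kappa)^2\right]dl,\qquad\max\kappa^2\le\frac KL+2\sqrt K\,\|\partial_l\kappa\|_2,\qquad KL\ge4\pi^2$$

imply $dK/ds\le2K^3-\|\partial_l\kappa\|_2^2$. Thus $K$ stays bounded for a time independent of $j$, and $\max|\kappa|$ is uniformly bounded at some moment within that time. A curvature bound persists for a definite time and bounds all derivatives of $\kappa$ at later moments [14]. A subsequence therefore converges smoothly, on an open time interval in $(0,3s_0)$, to a flow of immersed loops with turning number $\pm1$.

These loops are simple. As limits of simple loops, they could meet themselves only tangentially, with the two branches locally ordered. The strong maximum principle would make the branches coincide, and the coincidence would continue along the loop. For equal orientations the loop would be a multiple cover, which contradicts its turning number. For opposite orientations the tangent would reverse at the midpoint of the arc joining the two branches, which contradicts smoothness.

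By Ref. [14] and continuous dependence, smooth convergence now extends to all later times $s<s_*$. If $s_*>1$, the limit at $s=1$ is the boundary of $\lim\Omega^j_1$, so it does not depend on the subsequence. If $s_*\le1$, then $L(\gamma_1^j)\to0$, because length decreases and the limiting length vanishes as $s\to s_*$. Interlacing two sequences that approach the same $\gamma$ shows that they have the same limit. This proves the claim.

## Appendix D: The scaling limit and its amplitude

Rescale lengths so that $s=1$ and the cell size is $a=\hat\xi/\sqrt s\to0$. For a continuous, compactly supported $\varphi\ge0$, define

$$Z_a=\sum_\gamma\int_{\gamma_1}\varphi\,dl,\qquad\text{so that}\qquad\mathbb EZ_a=\sqrt s\,\rho(s)\int\varphi\,d^2x.$$

*Removing large loops.* Let $\psi$ be continuous and nonincreasing, with $\psi=1$ on $[0,1]$ and $\psi=0$ beyond $2$. Define $Z_a^M$ by giving each loop the weight $\psi(\mathrm{diam}\,\gamma_0/M)$. Equations (17) and (B4) give

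$$\mathbb E|Z_a-Z_a^M|\le CM^{-\alpha}\int\varphi\,d^2x\tag{D1}$$

uniformly in $a$.

A loop stays inside its initial convex hull, so the loops contributing to $Z_a^M$ lie in a fixed disc $B$. They have diameter greater than $2$, since their initial area exceeds $2\pi$. By Eqs. (17) and (B3), $Z_a^M$ is at most a constant times $\int_0^2dr\int_{B'}X(x,r)\,d^2x$, where $B'$ is a larger fixed disc. Equation (B2) then bounds its second moment uniformly in $a$.

*Roughness.* Put $p=2-\alpha/2$ and

$$H_a=1+4\sum_{\gamma\subset B,\ \mathrm{diam}\,\gamma\ge1}\ \sum_{k\ge0}2^{-kp}N_{2^{-k}}(\gamma).$$

Equation (B4) gives $\mathbb EH_a\le1+C|B|\sum_k2^{-k\alpha/2}$, which is finite and independent of $a$. The variable $H_a$ bounds the number of loops in the sum, and each of them obeys $N_r\le H_ar^{-p}$ for $r\le1$.

*Passing to the limit.* Camia and Newman proved that the set of percolation loops in the plane converges in law as $a\to0$ [21]. The convergence is in the Hausdorff metric built from the uniform distance between loops on the sphere, and the limit is CLE$_6$. The rounding and the shift move loops by $O(a)$ and do not affect it.

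We must check that two distinct loops do not merge in this limit. Suppose two loops in $B$, of diameter at least $1$, are within distance $\delta$ of each other. Near the leftmost point of their union, four wall arcs cross a half-annulus with radii $O(\delta)$ and $1/4$. They are bordered by five disjoint paths of constant sign. The half-plane exponent for $j$ such paths is $j(j+1)/6$ [29]. Summing over $O(\delta^{-2})$ positions bounds the probability, as $a\to0$, by $\delta^{3+o(1)}$. This vanishes as $\delta\to0$.

Now take any sequence $a\to0$. By tightness and Skorokhod's theorem, a subsequence can be realized on one probability space so that the loops converge almost surely and $H_a$ stays bounded, for every disc of integer radius. The finitely many relevant loops are matched one to one with CLE$_6$ loops, with probability tending to one. Appendix C applies to each of them. Hence $Z_a^M$ converges in probability, and also in mean by the second-moment bound. Equation (D1) removes the cutoff.

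The limit is $\int\varphi\,d\mathcal M$, where $\mathcal M$ is the total arclength measure of the evolved CLE$_6$ loops. By Appendix C it is a function of the CLE$_6$ alone, so its law is independent of the subsequence. The measure $\mathcal M$ is translation invariant in law. Its mean density is the constant $\Lambda$ of Eq. (13), and it is positive and finite by Eq. (7). A fixed circle almost surely carries no mass, so Eq. (16) follows as well.

*The weight at zero length.* By RSW and the Harris-FKG inequality [24], with probability at least $c(w)>0$ the disc of radius $w+4$ is covered by a net of $+$ paths whose holes have diameter below $1/2$. Every wall meeting the disc of radius $w+3$ is then confined to a hole and disappears before $s=1$. The other walls cannot touch the circle that shrinks from radius $w+3$ to $\sqrt{(w+3)^2-2}>w$. Therefore $P_w(\{0\})\ge c(w)$.

*Bounds on the amplitude.* Cardy and Ziff [18] found that the density of walls enclosing an area greater than $A_0\gg\hat\xi^2$, counting both signs, is asymptotically $1/(4\sqrt3\pi A_0)$. Their conformal field theory result is used only here. In the original units, the isoperimetric inequality gives

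$$\rho\ge\left\langle\sqrt{4\pi(A-2\pi s)_+}\right\rangle\simeq\int_0^\infty\sqrt{\frac\pi y}\,\frac{dy}{4\sqrt3\pi\,(y+2\pi s)}=\frac1{4\sqrt{6s}}.$$

For the upper bound, Eq. (8) shows that $V_r$ is at most the integral over $y$ of the number of crossings of the strip $y<x_\theta<y+r$. Thus $\langle V_r\rangle$ is at most the mean number of wall crossings per unit length of one such strip.

Cut the strip into rectangles of length $wr$. As $r/\hat\xi\to\infty$, the mean number of $+$ clusters joining the long sides of a rectangle tends to $\sqrt3w/4+O(1)$ for large $w$ [19]. Each cluster borders at most two wall crossings. Crossings that meet a short side contribute $O(1)$ by Eq. (B2). Letting $w\to\infty$ gives $\limsup_{r\to\infty}r\langle V_r\rangle\le\sqrt3/2$.

Since $r\langle V_r\rangle$ is uniformly bounded, we may integrate over $\theta$. Hence $\langle L_r\rangle\le\beta/r$ holds at large $r$ for any $\beta>\sqrt3\pi/4$. The resolution $r=2\beta/\rho$ used in Eq. (12) diverges at late times, so $\Lambda\le\sqrt2\beta$ for every such $\beta$. This gives Eq. (14).

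## Appendix E: Domain walls seeded by a Gaussian field

Set $\hat\xi=1$ and write the field as $\phi=\sqrt{2/\pi}\,e^{-|x|^2}\star W$, with $W$ a white noise. We use three results from Ref. [30]:

1. The zero lines are disjoint smooth loops.
2. Equation (B1) holds.
3. For a rectangle of fixed shape and large size $R$, the set $\{\phi\ge-R^{-3/2}\}$ crosses it with probability at most $1-c$.

The lower bound in Eq. (19) follows exactly as in the main text. For the upper bound we need a replacement for Eq. (B2).

Let $Q$ be an $R\times3R$ rectangle with $R$ large, and put $b=\ln R$. Let $n_Q$ be the number of zero arcs in $Q$ joining its long sides. Let $S$ be the largest number of these arcs that are pairwise more than $3b$ apart. Let $n_0$ be the largest number of zeros on a unit edge of $\mathbb Z^2$ within distance $R$ of $Q$.

Order the arcs along $Q$. If arcs $i<j$ come within $3b$ of each other, the segment joining them meets all the arcs between them. This segment lies in a lattice square of side at most $4b$, and each of these arcs must cross the boundary of that square. Thus $j-i+1\le16bn_0$, and

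$$n_Q\le(16bn_0+1)\,S.\tag{E1}$$

On a line, $\phi(x)=e^{-x^2/2}F(x)$, where $F=\sum_kg_kx^k/\sqrt{k!}$ has independent standard normal coefficients. By Jensen's formula, the number of zeros in $|x|\le1$ is at most $\log_2(\max_{|x|=2}|F|/|g_0|)$, with the maximum over the complex circle. This variable has an exponential tail. A union bound over $O(R^2)$ edges gives $\mathbb En_0^2\le C\ln^2R$.

To bound $S$, cut off the convolution kernel smoothly between radii $b-1$ and $b$, and call the resulting field $\phi_b$. The difference $\phi-\phi_b$ and its first two derivatives have variance $O(e^{-b^2})$. By the Sobolev and Markov inequalities, $\sup_Q|\phi-\phi_b|\le R^{-2}$ except on an event of probability at most $R^{-2}$.

Outside that event, each of the $S$ arcs is a crossing of $\{\phi_b\ge-R^{-2}\}$. These crossings are certified by the noise in disjoint sets of unit cells. By result 3, the probability of one such crossing is at most $1-c$. The van den Berg-Kesten-Reimer inequality bounds the probability of disjoint occurrence by the product of the probabilities, and it holds for continuous product spaces [31]. Therefore

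$$\Pr(S\ge k)\le(1-c)^k+R^{-2}.$$

Since $S\le CR$, we obtain $\mathbb ES^2\le C$. Equation (E1) and the Cauchy-Schwarz inequality then give $\mathbb En_Q\le C\ln^2R$.

Every annulus crossing counted by $X(x,r)$ crosses one of a fixed number of such rectangles with $R=r/20$. Equation (B3) thus gives $\langle N_r\rangle\le Cr^{-2}\ln^2(2+r)$ for large $r$. For bounded $r$ the same estimate follows from $N_r\le L/r$ and the Kac-Rice value $\rho(0)=1/2$. Inserting it in Eq. (17), and using $\rho(s)\le\rho(0)$ for $s\le1$, proves Eq. (19).
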